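\documentclass[11pt,reqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H^{d-1}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{\textbf{Hexagonal and lamellar ground states in a sharp-interface model for block copolymers}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the energy for diblock copolymer melts that consists of a perimeter and a $p$-Wasserstein cost. We prove that its ground states are exactly periodic in open ranges of the volume fraction, uniformly in the size of the system.

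In two dimensions, for $p=2$ and every sufficiently small positive volume fraction, the ground state is a triangular lattice of identical convex droplets. This was known only for the limit model in which the droplets are points. In every dimension, for every $p\ge1$ and all volume fractions near $1/2$, the ground state consists of flat, equally spaced lamellae. In particular, the planar model has a hexagonal, a lamellar and an inverted hexagonal phase.
\end{abstract}

\section{Introduction}

A melt of diblock copolymers separates on a fine scale into an A phase and a B phase. The pattern depends on the volume fraction $m$ of A: experiments show flat layers when $m$ is near $1/2$, and lattices of cylinders or spheres when one phase is in the minority. A basic mathematical problem is to derive these patterns from an energy, with no assumption of periodicity or shape.

\paragraph{The model.}
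We use the sharp-interface energy of Peletier and Veneroni \cite{PV}. Let $\T$ be a flat torus of dimension $d\ge2$, of any size and shape. A set $A\subset\T$ is \emph{admissible} if it has finite perimeter $P(A)$ and $|A|=m|\T|$. For $\sigma>0$ and $p\in[1,\infty)$ its energy is
\begin{equation}\label{E}
E(A)=\sigma P(A)+W_p\Big(\frac{1_{A^c}}{1-m},\frac{1_A}{m}\Big),
\end{equation}
where $W_p$ is the optimal transport cost for $|x-y|^p$. The first term is the interfacial energy and the second is the energy of the bonds between the blocks. The case $p=2$ describes linear springs. We identify sets in $\T$ with their periodic extensions to $\R^d$.

Bourne, Peletier and Roper \cite{BPR} let $m\to0$ in this energy and obtained a model of weighted points. Bourne, Peletier and Theil \cite{BPT} proved that for $d=p=2$ these points crystallise. Such a limit theorem does not show that minimisers of \eqref{E} are periodic for any $m>0$: an arbitrarily small perturbation can destroy periodicity in a large enough system. Here we treat \eqref{E} itself.

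\paragraph{The hexagonal phase.}

\begin{Theorem}[Hexagonal ground states]\label{Hex}
Let $d=p=2$. There is $m_0>0$ with the following property. For all $m\in(0,m_0)$ and $\sigma>0$ there are a triangular lattice $\mathcal T$, a convex set $D_*$ with the twelve point symmetries of $\mathcal T$, and a number $e$ such that
\[
E(A)\ge e|\T|
\]
for every torus $\T$ and every admissible $A$. Equality holds if and only if $A$ is a rigid motion of $D_*+\mathcal T$.
\end{Theorem}

\paragraph{The lamellar phase.}
A \emph{lamellar set} of period $2\ell$ is a rigid motion of $\{x: x_1/\ell\in(-m,m)+2\mathbb Z\}$. Put
\[
w_p=\int_0^1\big(m+\tau(1-2m)\big)^p\,d\tau,\qquad \ell=\Big(\frac{\sigma}{pw_p}\Big)^{\frac1{p+1}}.
\]

\begin{Theorem}[Lamellar ground states]\label{Lam}
For all $d\ge2$ and $p\ge1$ there is $\delta_0>0$ such that, if $|m-\frac12|<\delta_0$, then
\[
E(A)\ge (p+1)\,w_p\,\ell^p\,|\T|
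\]
for every $\sigma>0$, every torus $\T$ and every admissible $A$. Equality holds if and only if $A$ is a lamellar set of period $2\ell$.
\end{Theorem}

On any torus that fits the pattern, these theorems identify all global minimisers. Since \eqref{E} is symmetric under exchange of the phases, Theorem \ref{Hex} also gives an inverted hexagonal phase for $m>1-m_0$. The thresholds $m_0$ and $\delta_0$ are not explicit. We do not treat the volume fractions in between, nor the three-dimensional BCC conjecture of \cite{BPR}; see Section \ref{Open}.

\begin{Remark}[Bounded domains]
The same constants give the minimal energy per unit volume on a dilated Lipschitz domain $N\Omega$, with a total error $O(N^{d-1})$. For the upper bound, keep the cells of the pattern that lie in $N\Omega$, and split each cut cell in the ratio $m:1-m$ by a hyperplane. For the lower bound, place $N\Omega$ in a torus that fits the pattern and fill its complement in the same way.
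\end{Remark}

\paragraph{Ideas of the proofs.}
The droplets in Theorem \ref{Hex} have no explicit shape, and little is known about the regularity of their transport maps. We attach a rotated copy of the optimal Kantorovich potentials to each component of a competitor. By reflection symmetry all first-order errors cancel between neighbouring cells. Lipschitz bounds on the potentials then suffice to control the remaining errors.

The difficulty in Theorem \ref{Lam} is that for $m\ne\frac12$ the interface has a spontaneous curvature: locally, bending it lowers the energy at first order. Flat layers win only because neighbouring interfaces cannot all bend in the preferred way. We make this quantitative by following normals from each interface to the next and applying the area formula.

\paragraph{Related work.}
The use of transport rays for energies like \eqref{E} is due to Peletier and R\"oger \cite{PR}. It was used in \cite{PV} to study stripes for $d=2$, $p=1$ and $m=\frac12$, where there is no spontaneous curvature. Needle decompositions were used to bound products of perimeter and transport cost in \cite{CF}. Lemma \ref{Points} below is a quadratic form of the argument in \cite{BPT}, which rests on the moment inequality of Fejes T\'oth \cite{FT}; see also \cite{BC}. Lemma \ref{Drop} uses Fuglede's expansion \cite{Fu}. Section \ref{Flat} adapts De Giorgi's passage from small tilt to flatness, and Section \ref{Tube} uses the tube estimate of \cite{HK}.

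For other energies, exact stripes were obtained in anisotropic models in \cite{GS,DR}. Recently, lamellae have been shown to be minimal for isotropic Ohta--Kawasaki and Yukawa energies \cite{Re}, and the triangular lattice for planar Coulomb point charges \cite{OAI,MS}. These results concern quadratic interactions and do not apply to \eqref{E}. We know of no earlier proof of periodicity for \eqref{E} at any $m\neq\frac12$.

\paragraph{Outline of the paper.}
Theorem \ref{Hex} is proved in Section \ref{SHex} and Theorem \ref{Lam} in Section \ref{SLam}. The two sections are independent and have separate notation. By scaling, it suffices to prove each theorem for one value of $\sigma$, which may depend on $m$. Every admissible set is an $L^1$ limit of admissible polyhedral sets whose energies converge, so we prove the inequalities for polyhedral sets.

\section{The Hexagonal Phase}\label{SHex}

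Let $d=p=2$ and $\eps=\sqrt m$. We work with
\[
\cE(A)=\frac\lambda\eps P(A)+W_2\Big(1_{A^c},\frac{1-m}{m}1_A\Big),
\]
which is a multiple of \eqref{E}; the constant $\lambda$ is chosen below. Let $H$ be the regular hexagon of unit area centred at $0$. \emph{Symmetric} means invariant under the symmetries of $H$. Put
\[
c_n=\frac1{2n}\Big(\cot\frac\pi n+\frac13\tan\frac\pi n\Big),\qquad \lambda_0=\frac{c_6}{\sqrt\pi}.
\]
Then $c_6=\int_H|y|^2dy=0.16037\ldots$ and $c_n>1/(2\pi)$. The positive constants $c,C$ do not depend on $m$, $\T$ or $A$, and $\eps$ is always sufficiently small.

\subsection{The optimal cell.}

Fix a small $\delta_1>0$. Let $\mathcal V$ be the convex set of functions $v$ on the circle such that $\|v-1\|_{W^{1,\infty}}\le\delta_1$ and the Fourier modes $0,\pm1$ of $v-1$ vanish. For $v\in\mathcal V$ the set $D_v=\{re^{i\theta}:\pi r^2<v(\theta)\}$ has unit area. The \emph{median} of a convex body $K$ is the minimiser of $z\mapsto\int_K|x-z|\,dx$.

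\begin{Lemma}[Droplets in a weak field]\label{Drop}
Let $\lambda\in[\lambda_0/2,2\lambda_0]$, and let $g$ be symmetric and $10\eps$-Lipschitz on $B_1(0)$. Then $\lambda P(D_v)+\int_{D_v}g$ has a unique minimiser $D=D_{v_*}$ over $\mathcal V$. It is symmetric, $v_*\in H^1$ depends continuously on $(g,\lambda)$, and $P(D)=2\sqrt\pi+O(\eps)$.

If $g$ is $10\eps$-Lipschitz on $B_R(0)$ for a fixed $R\geq1$, then every convex $K\subset B_R(0)$ of unit area and median $0$ satisfies
\begin{equation}\label{drop}
\lambda P(K)+\int_Kg\ \ge\ \lambda P(D)+\int_Dg+c|K\triangle D|^2 .
\end{equation}
\end{Lemma}

\begin{proof}
We have $P(D_v)=\pi^{-1/2}\int(v+v'^2/(4v))^{1/2}d\theta$. At $v=1$ the second variation is a positive multiple of $\int(w'^2-w^2)$, which is at least $\frac35\|w\|_{H^1}^2$ when the modes $0,\pm1$ of $w$ vanish. So for small $\delta_1$ the perimeter is uniformly convex on $\mathcal V$ in the $H^1$ norm. Also $\int_{D_v}g=\int\Gamma(\theta,v(\theta))\,d\theta$, where $\partial_v\Gamma$ is $C\eps$-Lipschitz in $v$. Hence the whole functional is uniformly convex. This gives existence, uniqueness, symmetry and continuity, as well as \eqref{drop} for $K=D_v$. Comparison with $v=1$ gives the estimate for $P(D)$.

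Write a convex $K$ as $\{\pi r^2<v(\theta)\}$. The conditions on its area and median say exactly that the modes $0,\pm1$ of $v-1$ vanish. If $P(K)-2\sqrt\pi$ is below a small constant, then $K$ is close to a disc by Bonnesen's inequality, and convexity gives $v\in\mathcal V$. Otherwise the excess perimeter dominates the $O(\eps)$ terms, and \eqref{drop} holds again.
\end{proof}

For $D=D_v$ let $W_D$ be the cost of transporting $\frac{1-m}m1_{\eps D}$ to $1_{H\setminus\eps D}$ in the plane. Then $W_D=c_6+O(\eps)$. Let $\varphi_0$ be an optimal Kantorovich potential on $\eps\overline D$ with $\varphi_0(0)=0$. It is unique, because the optimal map is unique and $D$ is connected. Extend the potentials by
\[
\psi(y)=\min_{x\in\eps\overline D}\big(|x-y|^2-\varphi_0(x)\big),\qquad
\varphi(x)=\min_{|y|\le3}\big(|x-y|^2-\psi(y)\big).
\]
The pair $(\varphi,\psi)$ is optimal, it is symmetric if $D$ is, and
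\begin{equation}\label{dual}
\varphi(x)+\psi(y)\le|x-y|^2\qquad\text{for }x\in\R^2,\ |y|\le3 .
\end{equation}
Define
\[
g(\xi)=(1-m)\varphi(\eps\xi)-m\psi(\eps\xi),\qquad U(y)=\psi(y)-|y|^2 .
\]
The function $U$ is $2\eps$-Lipschitz and $\varphi$ is $8$-Lipschitz on $B_1(0)$, so $g$ is $10\eps$-Lipschitz on $B_{1/\eps}(0)$. Moreover $g(0),U(0)=O(\eps)$ and
\[
W_D=\int_Dg+\int_H\psi .
\]

\begin{Proposition}[A self-consistent cell]\label{Cell}
There are $\lambda=\lambda_0+O(\eps)$ and $D$ such that $D$ is the minimiser in Lemma \ref{Drop} for its own field $g$, and $\lambda P(D)=2W_D$. Put
\[
e=\lambda P(D)+W_D,\qquad J(a)=\lambda\sqrt a\,P(D)+\int_{\sqrt aD}g,
\]
and let $\bar U$ be the mean of $U$ on $\partial H$. After adding a constant of size $O(\eps)$ to $\varphi$ and subtracting it from $\psi$,
\begin{equation}\label{ident}
J'(1)=c_6,\qquad \bar U=e-3c_6=\alpha+\int_HU,\qquad\text{where }\alpha:=J(1)-2c_6=O(\eps).
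\end{equation}
\end{Proposition}

\begin{proof}
The pairs $(g,\lambda)$ in Lemma \ref{Drop} with $g(0)=0$ form a compact convex set. Send $(g,\lambda)$ to its minimiser $D$, and then to $(g_D-g_D(0),\,2W_D/P(D))$, where $g_D$ is the field just constructed from $D$. This maps the set into itself. It is continuous, by the Arzel\`a--Ascoli theorem and the uniqueness of the potentials. Schauder's theorem gives a fixed point.

Shifting the potentials by a constant adds this constant to $g$, and hence to $J'(1)=c_6+O(\eps)$. So we can arrange $J'(1)=c_6$. Weak duality for the dilated cell gives
\[
\int_{\sqrt aD}g+\int_{\sqrt aH}\psi\le a^2W_D
\]
for $a$ near $1$, with equality at $a=1$. Differentiating at $a=1$, we get
\[
\big(c_6-\tfrac12\lambda P(D)\big)+(2c_6+\bar U)=2W_D .
\]
Thus $\bar U=3W_D-3c_6=e-3c_6$. Finally, $e=J(1)+c_6+\int_HU$.
\end{proof}

From now on $\lambda,D,\varphi,\psi$ are those of Proposition \ref{Cell}. We set $D_*=\eps D$ and let $\mathcal T$ be the lattice with Voronoi cell $H$. Transporting within each cell shows that $\cE(D_*+\mathcal T)\le e|\T|$ on any torus that fits $\mathcal T$.

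\subsection{Weighted points.}

A \emph{site} is a point $x_i$ with a weight $\omega_i>0$. For a finite set of sites in $\T$, extended periodically, put $q_i(y)=|y-x_i|^2+\omega_i$ and $S=\min_iq_i$. Let $V_i=\{q_i=S\}$ be the power cells. We treat a cell without interior as empty, and if sites coincide we give the cell to one of them. If $V_i$ is a hexagon, choose a rotation $R_i$ that minimises the largest distance $\Delta_i$ between corresponding vertices of $V_i$ and $x_i+R_iH$, and put
\[
d_i=\min\{1,\ \Delta_i+|\omega_i-c_6|\}.
\]
Otherwise put $d_i=1$ and $R_i=\mathrm{Id}$.

\begin{Lemma}[Quadratic stability for weighted points]\label{Points}
If $S<2$ everywhere and all $\omega_i\le C$, then
\[
\int_\T S+\sum_i\frac{c_6^2}{\omega_i}\ \ge\ 3c_6|\T|+c\sum_id_i^2 .
\]
\end{Lemma}

\begin{proof}
A site with an empty cell contributes $c_6^2/\omega_i\ge c$. The other cells are convex polygons in $B_{\sqrt2}(x_i)$, with $\omega_i<2$. They meet edge to edge, so by Euler's formula their numbers of sides satisfy $\sum(n_i-6)\le0$. It therefore suffices to prove, for each nonempty cell, that
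\[
h:=\int_{V_i}|y-x_i|^2dy+(\omega_i-3c_6)|V_i|+\frac{c_6^2}{\omega_i}+0.006\,c_6(n_i-6)\ \ge\ cd_i^2 .
\]
Write $n=n_i$, $a=|V_i|$ and $\omega_i=c_6w$, so that $w<12.5$. The moment inequality \cite{FT,BPT} states that $\int_{V_i}|y-x_i|^2\ge c_na^2$, with equality only for the regular $n$-gon centred at $x_i$. Minimising over $a\geq0$ gives
\[
\frac h{c_6}\ge f(w)+\theta_nt+0.006(n-6),\qquad t=\frac{(3-w)_+^2}4,\quad f(w)=\frac1w-t,\quad\theta_n=1-\frac{c_6}{c_n}.
\]
Here $\theta_3=\frac16$, $\theta_4>0.037$, $\theta_5>0.009$, $\theta_7>-0.004$, and $\theta_n>-0.008$ for all $n$. For $w\le3$ we have $f(w)=(w-1)^2(4-w)/(4w)$.

If $w\notin[\frac23,\frac43]$, then $f\ge\frac1{18}$, while the other two terms sum to at least $-0.018$. If $w\in[\frac23,\frac43]$, then $f\ge0$ and $t\in[\frac{25}{36},\frac{49}{36}]$, and the other two terms sum to at least $0.0002$ for every $n\ne6$.

It remains to treat $n=6$. Then $h>0$ unless $d_i=0$, so by compactness we may assume that $d_i$ is small. Join $x_i$ to the vertices and to the feet of its perpendiculars on the sides. This gives twelve right triangles, with areas $a_k$ and with angles $\beta_k$ at $x_i$. The moment of such a triangle is $a_k^2\gamma(\beta_k)$, where $\gamma=\cot+\frac13\tan$. At $\beta=\pi/6$ we have $2\gamma\gamma''=\frac{4480}{81}>\frac{4096}{81}=4\gamma'^2$, so this function of $(a_k,\beta_k)$ has a positive definite Hessian there. Since $\sum a_k=a$ and $\sum\beta_k=2\pi$,
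\[
h\ge c\sum_k\Big[\Big(a_k-\frac a{12}\Big)^2+\Big(\beta_k-\frac\pi6\Big)^2\Big]+c_6\Big(a-\frac{3-w}2\Big)^2+c_6f(w)\ge cd_i^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{Hex}.}

Lifting to a finite cover does not increase the energy per unit area, so we may assume that discs of radius $10$ embed in $\T$. Let $A$ be polygonal, with components $A_i$. Put $m_i=|A_i|/\eps^2$ and $P_i=P(A_i)/\eps$. Fix a large absolute constant $M$, specified in Step 2. We call $A_i$
\begin{itemize}
\item \emph{large} if $m_i\ge M$;
\item \emph{thin} if $m_i<M$ and $\lambda P_i\ge4m_i$;
\item a \emph{droplet} otherwise.
\end{itemize}
A droplet has diameter at most $C\eps$, and $m_i\ge c$ by the isoperimetric inequality. Let $x_i$ be the median of its convex hull. Write $A_i=x_i+\eps C_i$, let $K_i$ be the convex hull of $C_i$, and put $a_i=|K_i|\in[c,C]$. We associate with the droplet the site $x_i$ with weight $\omega_i=c_6/\sqrt{a_i}$.

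\medskip
\emph{Step 1: Filling the holes.}
Let $S$ be defined by the droplet sites, with $S=\infty$ if there are none. If $S(z)\ge2$ for some $z$, add a site at $z$ with weight $1$. Since $\sqrt S$ is $1$-Lipschitz, this lowers $\int\min\{S,2\}$ by at least
\[
\int\big(1-2\sqrt2\,|y-z|\big)_+dy=\frac\pi{24}>c_6^2 .
\]
Repeat this until the new function is less than $2$ everywhere. From now on $V_i,R_i,d_i$ refer to the enlarged set of sites, while $S$ still refers to the droplets alone. Lemma \ref{Points} gives
\begin{equation}\label{h1}
\int_\T\min\{S,2\}+\sum_{\rm droplets}\frac{c_6^2}{\omega_i}\ge3c_6|\T|+c\sum_{\rm sites}d_i^2 .
\end{equation}

\emph{Step 2: Duality.}
For droplets put $U_i(y)=U(R_i^{-1}(y-x_i))$ and $\Psi_i=q_i+U_i$. Define
\[
\Psi_0=\min\{2,\min_i\Psi_i\},\qquad\Psi=\min\{\Psi_0,\ \dist(\cdot,A_{\rm large})^2-1\},
\]
where $A_{\rm large}$ is the union of the large components. Let $\Phi=1$ on large components, $\Phi=-2$ on thin ones, and $\Phi(x)=\varphi(R_i^{-1}(x-x_i))-\omega_i$ on the droplet $A_i$. By \eqref{dual} and $\Psi\le2$ we have $\Phi(x)+\Psi(y)\le|x-y|^2$ for all $x\in A$ and $y\in\T$. Therefore
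\[
\cE(A)\ge\int_\T\Psi+\sum_i\Big[\lambda P_i+\frac1m\int_{A_i}\big((1-m)\Phi-m\Psi\big)\Big].
\]
The bracket is at least $2m_i$ for a thin component, and at least $\lambda P_i+m_i/2$ for a large one.

We have $\Psi_0-\Psi\le3$, and this difference vanishes outside the $2$-neighbourhood of $A_{\rm large}$. Take a maximal $2$-separated subset of a large $A_i$. If it has more than one point, then every circle of radius less than $1$ about one of its points either lies in $A_i$ or meets $\partial A_i$. So it has at most $1+2|A_i|+2P(A_i)$ points, and the $2$-neighbourhood of $A_i$ has area at most $16\pi(1+2\eps^2m_i+2\eps P_i)$. With $M=400\pi$ we conclude that
\begin{equation}\label{h2}
\cE(A)\ge\int_\T\Psi_0+\sum_{\rm droplets}j_i+\frac14\sum_{\rm others}m_i,\qquad j_i=\lambda P_i+\int_{C_i}\big(g(R_i^{-1}\xi)-\omega_i\big)d\xi .
\end{equation}

\emph{Step 3: The droplets.}
The integrand in $j_i$ is at most $-c$ on $K_i$, and $P(K_i)\le P_i$. So replacing $C_i$ by $K_i$ lowers $j_i$ by at least $c|K_i\setminus C_i|$. Write $a=a_i$, $K=R_i^{-1}K_i/\sqrt a$ and $g_a(\xi)=\sqrt a\,g(\sqrt a\,\xi)$. On bounded sets $|g_a-g|\le C\eps|a-1|$. By \eqref{drop},
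\[
\sqrt a\Big(\lambda P(K)+\int_Kg_a\Big)\ge J(a)+c|K\triangle D|^2-C\eps|a-1|\,|K\triangle D| .
\]
The derivative of $J(a)-2c_6\sqrt a$ is $C\eps$-Lipschitz, and by \eqref{ident} it vanishes at $a=1$. Also $\omega_ia=c_6\sqrt a=c_6^2/\omega_i$ and $|a-1|\le Cd_i$. Hence
\begin{equation}\label{h3}
j_i\ge\frac{c_6^2}{\omega_i}+\alpha-C\eps d_i^2+cb_i,\qquad b_i=|K_i\setminus C_i|+\big|(K_i/\sqrt{a_i})\triangle R_iD\big|^2 .
\end{equation}

\emph{Step 4: The cells.}
Fix a small $\delta_2>0$. Call a site \emph{regular} if every site $j$ within distance $4$ of it, itself included, has $d_j\le\delta_2$. The added sites have $d_j>\delta_2$. Sites with $d_j\le\delta_2$ are uniformly separated, so there are at most $C\sum d_j^2$ irregular sites. On their cells we use only $\Psi_0\ge\min\{S,2\}-C\eps$.

Let $i$ be regular and $y\in V_i$. The six neighbouring cells are nearly regular hexagons, and together with $V_i$ they cover the $\frac12$-neighbourhood of $V_i$. Any other site within distance $4$ has a cell containing $B_{1/2}(x_j)$, so $|y-x_j|\ge1$. Since $|y-x_i|<0.7$, only $i$ and its six neighbours can attain the minimum defining $\Psi_0(y)$.

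Let $j$ be a neighbour, and let $t$ be the distance from $y$ to the line containing the common edge. Then $q_j(y)-q_i(y)=2|x_i-x_j|t\ge2t$. Reflection in this line maps $x_i+R_iH$ onto $x_j+R_jH$, up to an error $C(d_i+d_j)$. As $U$ is symmetric and $2\eps$-Lipschitz, $|U_i(y)-U_j(y)|\le C\eps(t+d_i+d_j)$. Thus $\Psi_i-\Psi_j\le C\eps(d_i+d_j)-t$. Integrating the positive part gives
\[
\int_{V_i}\Psi_0\ge\int_{V_i}S+\int_{V_i}U_i-C\eps^2\sum_{j\text{ neighbour of }i}(d_i+d_j)^2 .
\]
To first order, $\partial V_i$ is obtained from $\partial(x_i+R_iH)$ by a normal displacement that is affine on each edge. On each edge $U_i$ is even about the midpoint and has mean $\bar U$. Hence, by the Lipschitz bound and \eqref{ident},
\[
\alpha+\int_{V_i}U_i=\alpha+\int_HU+\bar U(|V_i|-1)+O(\eps d_i^2)=\bar U|V_i|+O(\eps d_i^2).
\]
Now sum over all sites, using $\alpha,\bar U=O(\eps)$ and $|V_i|\le2\pi$ for the irregular ones:
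\begin{equation}\label{h4}
\int_\T\Psi_0+\sum_{\rm droplets}\alpha\ge\int_\T\min\{S,2\}+\bar U|\T|-C\eps\sum_{\rm sites}d_i^2 .
\end{equation}

\emph{Step 5: Conclusion.}
Since $3c_6+\bar U=e$, the estimates \eqref{h1}--\eqref{h4} give, for small $\eps$,
\begin{equation}\label{hexstab}
\cE(A)\ge e|\T|+c\Big(\sum_{\rm sites}d_i^2+\sum_{\rm droplets}b_i+\sum_{\rm others}m_i\Big).
\end{equation}
This proves the lower bound, which $D_*+\mathcal T$ attains.

Suppose that an admissible $A$ attains it. Apply \eqref{hexstab} to polygonal approximations of $A$. The bracket tends to zero, so eventually all sites are regular droplet sites, and their number is bounded. Along a subsequence, the cells converge to an edge-to-edge tiling by hexagons $x_i+R_iH$. The droplets and their convex hulls converge to $x_i+\eps R_iD$, and the remaining mass vanishes. Thus $A$ is a rigid motion of $D_*+\mathcal T$. Applying this to $D_*+\mathcal T$ itself shows that $D_*$ is convex. \qed

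\section{The Lamellar Phase}\label{SLam}

By symmetry we assume that $\delta:=1-2m\ge0$, and $\delta$ is small. We take $\sigma=pw_p$, so that $\ell=1$. Lamellar sets now always have period $2$. They have unit perimeter per unit volume, and monotone transport across each interface shows that their energy is at most $(p+1)w_p|\T|$.

Let $A$ be polyhedral, with outer normal $\nu$, and abbreviate the transport term in \eqref{E} by $W_p$. The notation $f\lesssim g$ means $f\le Cg$. All constants depend only on $d$ and $p$.

\subsection{Transport rays.}

Let $\phi$ be a $1$-Lipschitz Kantorovich potential for $W_1$, increasing from $A$ to $A^c$. A \emph{ray} is a maximal open segment on which $\phi$ increases at unit rate, and $n=\nabla\phi$ is its direction. We set $n=0$ off the rays. We use the following standard facts \cite{EG,CFM,FM,K}.
\begin{itemize}
\item The rays are disjoint and cover $\T$ up to a null set. On the set of points at distance at least $r$ from both ends of their rays, $n$ is $C/r$-Lipschitz.
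\item On the rays that cross a hypersurface transversally at points $x$, the volume element at $x+tn(x)$ is $\rho(t)\,dt\,|n\cdot\nu|\,d\cH(x)$. Here $\rho(t)=\prod_{j=1}^{d-1}(1+t\kappa_j)$, and the $\kappa_j$ are real. The approximate derivative of $n$ at $x+tn(x)$ is symmetric, with eigenvalues $0$ and $\kappa_j/(1+t\kappa_j)$.
\item On almost every ray, $A$ has the fraction $m$ of the mass $\rho\,dt$. Monotone rearrangement along the rays moves mass forwards and is optimal for $W_1$.
\end{itemize}
Almost every ray crosses $\partial A$ transversally, at finitely many points. Parametrise it as $t\in(-a,b)$, with $t=0$ at the first crossing. Let $M=\int\rho$ be its mass, $N$ the sum of $\rho$ over its crossings, and $w$ its transport cost. Put $X=\frac12N+w-M$ and $H=\sum_j\kappa_j$. With $d\pi=|n\cdot\nu|\,d\cH$ on the first crossings, the area formula gives
\begin{equation}\label{rays}
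\tfrac12P(A)+W_1-|\T|=\tfrac12\int_{\partial A}(1-|n\cdot\nu|)\,d\cH+\int X\,d\pi .
\end{equation}

\begin{Lemma}[One ray]\label{Ray}
Fix a sufficiently small $\eps_1>0$. If $\delta$ is small, then almost every ray satisfies one of the following.
\begin{itemize}
\item[(i)] $X\ge c(M+N)$.
\item[(ii)] The ray has one crossing, $D:=|\kappa|+|a-m|+|b-(1-m)|\le\eps_1$, and $X\ge cD^2-\delta H/6$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $u\in(0,M)$ be the mass coordinate and write $\rho=I(u)$. Since $\rho$ is log-concave, $I$ is concave. The monotone rearrangement moves the particle $q\in(0,M)$ from $u_A(q)$ to $u_B(q)>u_A(q)$. These functions increase at rates at least $m$ and $1-m\geq m$. The particle travels the distance $l(q)=\int_{u_A}^{u_B}du/I$, and $w=\int l\,dq$.

Call a crossing \emph{forward} if it leads from $A$ to $A^c$. Every particle passes a forward crossing. Those that pass the forward crossing $u_k$ form an interval $Q_k=(q_0,q_0+F)$. The path of $q=q_0+F\tau$ contains $[u_k-mF(1-\tau),\,u_k+mF\tau]$. By Jensen's inequality and concavity, $l(q)\ge mF/I(u_k+mF(\tau-\frac12))$. Using concavity again,
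\begin{equation}\label{flux}
m\int_{Q_k}\frac{dq}{l}\le I(u_k).
\end{equation}
Let $N_+$ be the sum of $I$ over the forward crossings, and let $I_*=I(u_*)$ be its largest term. Two consecutive forward crossings are separated by a backward one, so concavity gives $N-N_+\ge N_+-I_*$. By \eqref{flux},
\[
\tfrac12N+w\ge\tfrac12(N-N_+)+\int_0^M\Big(\frac m{2l}+l\Big)dq .
\]

Consider a sequence of rays with $\delta\to0$ and $\limsup X/M\le0$. Multiply $\rho$ by a constant so that $M=1$. The last inequality forces $l\to\frac12$ in measure, $N_+\to1$ and $N-N_+\to0$. Hence $I_*\to1$, and by \eqref{flux} almost all particles pass $u_*$. It follows that $u_*\to\frac12$, $u_A(q)\to q/2$ and $u_B(q)\to(1+q)/2$.

A subsequence of the functions $I$ converges locally uniformly to a concave $I_\infty$ with $I_\infty(\frac12)=1$ and
\[
\int_{q/2}^{(1+q)/2}\frac{du}{I_\infty}=\frac12\qquad\text{for all }q\in(0,1).
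\]
Thus $I_\infty(u)=I_\infty(u+\frac12)$, and concavity gives $I_\infty\equiv1$. Take the origin of $t$ at $u_*$. The polynomials $\rho$ have bounded degree and tend to $1$ on $(-\frac12,\frac12)$, so $\kappa\to0$ and $a,b\to\frac12$. Any further crossing would add almost $1$ to $N$, so eventually there is none.

This shows that a ray either has one crossing and $D\le\eps_1$, or has $X\ge cM$. Together with $X\ge\frac12N-M$, the second alternative gives (i). In the first, measure $u$ from the crossing, where $\rho=1$. Then $t=u-\frac12Hu^2+\frac16(2H^2+|\kappa|^2)u^3+O(|\kappa|^3)$, and
\[
w=\frac1{1-m}\int_0^{(1-m)M}t\,du-\frac1m\int_{-mM}^0t\,du .
\]
Therefore
\[
X=\frac{(M-1)^2}2-\frac{\delta HM^3}6+\frac{m^3+(1-m)^3}{24}\,(2H^2+|\kappa|^2)M^4+O(|\kappa|^3).
\]
Since $a=mM+O(|\kappa|)$ and $b=(1-m)M+O(|\kappa|)$, this gives (ii).
\end{proof}

Let $\Sigma$ be the set of crossings of rays of type (ii) at which $|n-\nu|\le\frac1{10}$. We call the rays through $\Sigma$ \emph{good}. The \emph{excess measure} $\mu$ is the sum of three parts:
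\begin{itemize}
\item $\cH$ on $\partial A\setminus\Sigma$;
\item $(D^2+|n-\nu|^2)\,\cH$ on $\Sigma$;
\item Lebesgue measure on the complement of the good rays.
\end{itemize}
Put $\cX=\mu(\T)$. Rays of type (ii) that are not good are paid for by the first term on the right of \eqref{rays}. So Lemma \ref{Ray} gives
\begin{equation}\label{basic}
\tfrac12P(A)+W_1\ge|\T|+c\cX-\frac\delta6\int_\Sigma H\,d\pi .
\end{equation}
The last term is the spontaneous curvature. Our aim is to show that $\int_\Sigma H\,d\pi\lesssim\cX$.

\subsection{Small excess implies flat layers.}\label{Flat}

Extend $\mu$ periodically and define the local excess $\eta$ by
\[
\eta(z)^2=\int_{\R^d}e^{-|z-y|}d\mu(y).
\]
The values of $\eta$ at points a bounded distance apart are comparable, and $\int_\T\eta^2=C\cX$. In particular, a periodic measure whose mass in each $B_1(z)$ is $\lesssim\eta(z)^2$ has mass $\lesssim\cX$ in $\T$.

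\begin{Lemma}[Local rigidity]\label{Rigid}
There is $\eta_0>0$ such that, if $\eta(z)\le\eta_0$, then some lamellar set $L$ satisfies
\[
\int_{(A\triangle L)\cap B_{10}(z)}\dist(x,\partial L)\,dx\lesssim\eta(z)^2,\qquad|(A\triangle L)\cap B_{10}(z)|\lesssim\eta(z).
\]
\end{Lemma}

\begin{proof}
The second estimate follows from the first. Write $\eta=\eta(z)$. We work in $B_{100}(z)$, which has $\mu$-measure $\lesssim\eta^2$. Let $G=\{x+tn(x):x\in\Sigma,\ |t|\le\frac14\}$. Extend $n|_G$ to a $\Lambda$-Lipschitz field $\bar n$ with $|\bar n|\le1$, where $\Lambda\geq1$ is a constant. Put $r_0=1/(100\Lambda)$ and $r=r_0/100$.

A segment from $A^c$ to $A$ must enter $A$. So for every ball $Q$ of radius at most $r_0$ and every cone $\mathcal C$,
\begin{equation}\label{pairs}
\big|\{(x,y)\in Q^2:x\notin A,\ y\in A,\ y-x\in\mathcal C\}\big|\le\int_{\mathcal C\cap B_1(0)}\int_{\partial A\cap Q}(-v\cdot\nu)_+\,d\cH\,dv .
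\end{equation}

\emph{Step 1: A dichotomy.}
Suppose that $Q=B_{r_0}(x_0)$ meets $\Sigma$. For some unit vector $e_0$ we have $|\bar n-e_0|\le\frac1{50}$ on $Q$, and hence $|\nu-e_0|\le\frac15$ on $\Sigma\cap Q$. For $\mathcal C=\{v\cdot e_0\ge|v|/2\}$, only $\partial A\setminus\Sigma$ contributes to \eqref{pairs}. So for $t\le8r$ the balls $B^0=B_t(x_0)$ and $B^\pm=B_{2t}(x_0\pm10te_0)$ satisfy
\begin{equation}\label{caps}
|B^0\setminus A|\,|B^+\cap A|+|B^-\setminus A|\,|B^0\cap A|\lesssim\eta^2 .
\end{equation}
Call $x_0$ \emph{mixed} if each phase fills at least the fraction $6^{-d}/2$ of $B_r(x_0)$. If $x_0$ is not mixed, take $t=r/12$ in \eqref{caps}. It shows that one phase has volume $\lesssim\eta^2$ in $B^0$. Good rays carry both phases, so
\begin{equation}\label{unmixed}
\cH\big(\Sigma\cap B_{r/24}(x_0)\big)\lesssim\eta^2 .
\end{equation}
This also holds, trivially, if $Q$ does not meet $\Sigma$.

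\emph{Step 2: Near a mixed point, $A$ is almost a half-space.}
Let $x_0$ be mixed. By the relative isoperimetric inequality, $Q$ meets $\Sigma$. Taking $t=8r$ in \eqref{caps} gives $|B^+\cap A|+|B^-\setminus A|\lesssim\eta^2$. The maps $F_\tau=\mathrm{id}+\tau\bar n$, $|\tau|\le10t$, are uniformly bi-Lipschitz, and $F_{\pm10t}^{-1}(B^0)\subset B^\mp$. So for all $x\in B^0$ outside a set of measure $\lesssim\eta^2$, the path $\tau\mapsto F_\tau^{-1}(x)$ joins the two phases and meets $\partial A$. If it meets $\Sigma$, then $x\in G$. The set swept out by $\partial A\setminus\Sigma$ has volume $\lesssim\eta^2$. Hence $|B^0\setminus G|\lesssim\eta^2$.

Almost everywhere on $G$ we have $|\nabla\bar n|\lesssim|\kappa|$. Poincar\'e's inequality therefore gives a unit vector $e$ with $\int_{B^0}|\bar n-e|^2\lesssim\eta^2$. Since $n$ is constant on rays, in $Q'=B_{4r}(x_0)$ we obtain
\[
\int_{\Sigma\cap Q'}|n-e|^2d\cH+\int_{\partial A\cap Q'}|\nu-e|^2d\cH\lesssim\eta^2 .
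\]
Apply \eqref{pairs} in $Q'$ with $\mathcal C=\{v\cdot e>0\}$. Since $(-v\cdot\nu)_+\le(|\nu-e|-v\cdot e)_+$, its right side is $\lesssim\eta^2$.

Let $\Pi$ be the half-space with outer normal $e$ and $|\Pi\cap Q'|=|A\cap Q'|$. Counting pairs $x\in\Pi\setminus A$, $y\in A\setminus\Pi$ gives $|(A\triangle\Pi)\cap Q'|\lesssim\eta$. In particular $\partial\Pi$ meets $B_r(x_0)$. Each $y\in(A\setminus\Pi)\cap Q'$ is counted together with a set of points $x$ of measure at least $c\dist(y,\partial\Pi)-C\eta$, and the same holds with the phases exchanged. Thus
\[
\int_{(A\triangle\Pi)\cap Q'}\dist(\cdot,\partial\Pi)\lesssim\eta^2 .
\]

\emph{Step 3: Continuation to sheets.}
The points of $\partial\Pi\cap B_{3r}(x_0)$ are mixed. Their half-spaces agree with $\Pi$ up to $O(\eta)$ in position and direction, since both approximate $A$ in a common ball. Repeating this a bounded number of times extends the estimates of Step 2 to the $3r$-neighbourhood of $\partial\Pi\cap B_{70}(z)$. We call $\partial\Pi$ a \emph{sheet}.

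Let $x\in\Sigma\cap B_{60}(z)$ lie at distance $h<2r$ from the sheet. A piece of its ray of length $h/2$ lies in $A\triangle\Pi$, at distance at least $h/2$ from the sheet. Hence the function $\epsilon=D+|n-\nu|+|n-e|+h$ satisfies $\int\epsilon^2d\cH\lesssim\eta^2$ over these points. In particular, those with $h\ge r/2$ have area $\lesssim\eta^2$.

Cover $B_{30}(z)$ by a bounded number of balls of radius $r/24$, and take the sheets of their mixed centres. If two sheets come within distance $r$ of each other in $B_{35}(z)$, they agree up to $O(\eta)$, and we keep only one. For the remaining sheets $\partial\Pi_j$, let $\Sigma_j$ be the set of points of $\Sigma\cap B_{30}(z)$ within distance $r/2$ of $\partial\Pi_j$. These sets are disjoint. By \eqref{unmixed} they exhaust $\Sigma\cap B_{30}(z)$ up to area $O(\eta^2)$.

\emph{Step 4: The sheets are stacked.}
Let $S_j$ be the slab of points whose signed height above $\partial\Pi_j$ lies in $(-m,1-m)$, and let $Y_j$ be the union of the rays through $\Sigma_j$. On such a ray the height is $t+O(\epsilon)$, so $|Y_j\setminus S_j|\lesssim\eta$. Thus the slabs cover $B_{21}(z)$ up to volume $O(\eta)$.

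Let $\xi\ge0$ be a smooth cutoff, supported in $B_{21}(z)$ and equal to $1$ on $B_{20}(z)$. Write $x'$ for the projection of $x$ onto $\partial\Pi_j$, and put $\bar\xi(x)=\int_{-m}^{1-m}\xi(x'+te_j)\,dt$, where $e_j$ is the normal of $\Pi_j$. Then
\[
\int_{Y_j}\xi=\int_{\Sigma_j}\bar\xi\,d\cH+O(\eta)=\int_{\partial\Pi_j}\bar\xi\,d\cH+O(\eta)=\int_{S_j}\xi+O(\eta).
\]
The middle equality follows from the divergence theorem on $A$ and on $\Pi_j$, applied to $\bar\xi e_j$ times a cutoff in the height. The $Y_j$ are disjoint, so $\sum_j\int_{S_j}\xi\le\int\xi+O(\eta)$. Hence the slabs also overlap by only $O(\eta)$ in $B_{20}(z)$.

If finitely many slabs tile a ball exactly, each face inside the ball is shared by two of them, so they form a parallel stack. By compactness, for small $\eta_0$ our slabs are close to such a stack in $B_{15}(z)$. The thin region between two consecutive faces meets no third slab, and so it is either uncovered or covered twice. Its volume is therefore $O(\eta)$, and the two faces agree up to $O(\eta)$.

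Consecutive slabs have opposite orientations. Otherwise both phases would fill a definite part of a small ball on their common face, and $\partial A$ would have area at least $c$ there. This is impossible, because the ball is far from all the sheets.

Thus the sheets agree up to $O(\eta)$ with the oriented boundary of a lamellar set $L$. On a ray through $\Sigma_j$, the set $A\triangle L$ is confined to $|t|\lesssim\epsilon+\eta$. The ray therefore contributes $O(\epsilon^2+\eta^2)$ to the integral in the lemma. The rest of $B_{10}(z)$ has volume $O(\eta^2)$.
\end{proof}

\subsection{The volume of tubes.}\label{Tube}

The next result says that a one-sided tube around the interface cannot gain volume at first order in the curvature.

\begin{Proposition}[Tube inequality]\label{TubeP}
There is a $1$-Lipschitz function $s:\T\to[-2,2]$ with
\begin{equation}\label{height}
\int_As_++\int_{A^c}s_-\lesssim\cX
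\end{equation}
and the following property. Let $G_A,G_B$ be $k$-Lipschitz functions with $G_A(0)=G_B(0)$. Let $G=G_A$ on $(-\infty,0]$ and $G=G_B$ on $[0,\infty)$. If $G$ is nonnegative and supported in $[-1,1]$, then
\begin{equation}\label{tube}
\int_AG_A(s)+\int_{A^c}G_B(s)\le P(A)\int_\R G+Ck\cX .
\end{equation}
\end{Proposition}

\begin{proof}
Let $K$ be a smooth radial mollifier that is positive exactly on $B_{1/10}(0)$. Put $\tilde A=\{K*1_A>\frac12\}$ and $\Gamma=\partial\tilde A$. Let $s$ be the signed distance to $\Gamma$, negative in $\tilde A$ and truncated at $\pm2$.

If $\eta(z)\le\eta_0$, then Lemma \ref{Rigid} gives $\|K*1_A-K*1_L\|_{C^2(B_9(z))}\lesssim\eta(z)$. Decrease $\eta_0$ if necessary. By the implicit function theorem, near $z$ the set $\Gamma$ consists of graphs over the planes of $\partial L$, with $C^2$ norm $\lesssim\eta(z)$. In particular
\[
\int_{(A\triangle\tilde A)\cap B_1(z)}(|s|+\eta)\lesssim\eta(z)^2 .
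\]
The same estimate is trivial if $\eta(z)>\eta_0$. Summing gives \eqref{height}.

Let $\vartheta\in[0,1]$ be a Lipschitz function of $\eta$, equal to $1$ for $\eta\le\eta_0/2$ and to $0$ for $\eta\ge\eta_0$. Then $1-\vartheta$, $|\nabla\vartheta|$ and the oscillation of $\vartheta$ over bounded distances are all $O(\eta^2)$. On $\Gamma_0=\Gamma\cap\{\eta\le\eta_0\}$ the principal curvatures $k_j$ are $O(\eta)$, and $\int_{\Gamma_0}\eta^2d\cH\lesssim\cX$. Let $H_\Gamma=\sum_jk_j$. We claim that
\begin{equation}\label{two}
\int_\Gamma\vartheta\,d\cH\le P(A)+C\cX,\qquad\Big|\int_\Gamma\vartheta H_\Gamma\,d\cH\Big|\lesssim\cX .
\end{equation}

For the first estimate, let $Z=\vartheta\,\zeta(s)\nabla s$, where $\zeta$ is a cutoff that equals $1$ near $0$ and is supported in $(-\frac15,\frac15)$. Then $|Z|\le1$ and $|\operatorname{div}Z|\lesssim\eta+|s|$. Hence
\[
\int_\Gamma\vartheta=\int_{\tilde A}\operatorname{div}Z\le P(A)+\int_{A\triangle\tilde A}|\operatorname{div}Z|\le P(A)+C\cX .
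\]

For the second, follow the outer normal from $x\in\Gamma_0$ until it meets $\Gamma$ again, at $T(x)=x+l(x)\nu_\Gamma(x)$. By the local description of $\Gamma$, we have $l=2(1-m)+O(\eta)$. The map $T$ is injective: two preimages of a point would lie on the same nearly flat graph, whose normals do not meet within distance $2$. Its Jacobian is at least $\prod_j(1+lk_j)=1+2(1-m)H_\Gamma+O(\eta^2)$. By the area formula,
\[
\int_\Gamma\vartheta\ \ge\ \int_{\Gamma_0}(\vartheta\circ T)\operatorname{Jac}T\ \ge\ \int_\Gamma\vartheta\big(1+2(1-m)H_\Gamma\big)-C\cX .
\]
So $\int\vartheta H_\Gamma\lesssim\cX$. Following the inner normal gives the opposite bound, and \eqref{two} is proved.

A point $y$ with $|s(y)|\le1$ has a nearest point $x\in\Gamma$, and $1\le\vartheta(x)+C\eta(y)^2$. Using normal coordinates, $\|G\|_\infty\le k$ and \eqref{two}, we find
\[
\int_\T G(s)\le\int_\Gamma\vartheta\int_\R G(t)\prod_j(1+tk_j)\,dt\,d\cH+Ck\cX\le P(A)\int_\R G+Ck\cX .
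\]
By \eqref{height}, the left side of \eqref{tube} differs from $\int_\T G(s)$ by $O(k\cX)$.
\end{proof}

\subsection{Proof of Theorem \ref{Lam}.}

\emph{Step 1: The curvature term.}
Let $x\in\Sigma$. Since $s$ is $1$-Lipschitz, the ray through $x$ contributes at least $c\,s(x)^2$ to the left side of \eqref{height}. So $\int_\Sigma s^2d\pi\lesssim\cX$.

Take $G_A(t)=(1+8t)_+$ and $G_B(t)=(1-4t)_+$, so that $\int G=\frac3{16}$. On the ray through $x$ we have $s\le s(x)+t$ for $t>0$ and $s\ge s(x)+t$ for $t<0$. Its contribution to the left side of \eqref{tube} is therefore at least
\[
\int_{-a}^0G_A(s(x)+t)\rho\,dt+\int_0^bG_B(s(x)+t)\rho\,dt=\frac3{16}+\frac H{128}+O\big(s(x)^2+|\kappa|^2\big).
\]
The terms linear in $s(x)$ cancel because $G_A(0)=G_B(0)$. The other rays contribute nonnegative amounts, and $P(A)-\pi(\Sigma)\lesssim\cX$. Hence \eqref{tube} gives $\int_\Sigma H\,d\pi\lesssim\cX$. For small $\delta$, \eqref{basic} becomes
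\begin{equation}\label{pone}
\tfrac12P(A)+W_1\ge|\T|+c\cX .
\end{equation}

\emph{Step 2: General $p$.}
Put $k_p=pm^{p-1}$. Let $h(t)=t^p-k_pt$ for $t\ge m$, and $h(t)=h(m)$ for $t\le m$. Then $h$ is convex and nondecreasing, $t^p\ge k_pt+h(t)$ for $t\ge0$, and $h'(1-m)\lesssim\delta$.

In a lamellar set, the particle $\tau\in[0,1]$ moves from depth $\alpha(\tau)=m(1-\tau)$ to height $\beta(\tau)=(1-m)\tau$. It travels the distance $l(\tau)=\alpha(\tau)+\beta(\tau)\in[m,1-m]$. Define $f_A$ on $[0,m]$ and $f_B$ on $[0,1-m]$ by
\[
f_A'(\alpha(\tau))=f_B'(\beta(\tau))=h'(l(\tau)),\qquad f_A(\alpha(\tau))+f_B(\beta(\tau))=h(l(\tau)).
\]
Extend both functions as constants to the right, and with slope $h'(1-m)$ to the left. Since $h$ is convex and nondecreasing, $\alpha(\tau)$ decreases and $\beta(\tau)$ increases, we have
\[
f_A(\alpha)+f_B(\beta)\le h(\alpha+\beta)\qquad\text{for all }\alpha,\beta\in\R .
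\]
In particular $h(|x-y|)\ge f_A(-s(x))+f_B(s(y))$. Set
\[
G_A(t)=\frac{f_A(m)-f_A(-t)}m,\qquad G_B(t)=\frac{f_B(1-m)-f_B(t)}{1-m}.
\]
These functions are $C\delta$-Lipschitz, and both equal $\int_0^1h'(l)\,d\tau$ at $0$. The resulting $G$ is nonnegative and supported in $[-m,1-m]$. Since $\int_0^1l\,d\tau=\frac12$,
\[
\int G=\int_0^1l\,h'(l)\,d\tau=pw_p-\frac{k_p}2,\qquad f_A(m)+f_B(1-m)-\int G=\int_0^1h(l)\,d\tau=w_p-\frac{k_p}2 .
\]
Integrate the inequalities for $|x-y|^p$ against an optimal plan for $W_p$, and apply \eqref{tube}. This gives
\[
W_p\ge k_pW_1+\big((p+1)w_p-k_p\big)|\T|-\Big(pw_p-\frac{k_p}2\Big)P(A)-C\delta\cX .
\]
Adding $pw_pP(A)$ and using \eqref{pone}, we obtain, for small $\delta$,
\begin{equation}\label{lamstab}
E(A)\ge(p+1)w_p|\T|+c\cX .
\end{equation}

\emph{Step 3: Equality.}
Lamellar sets attain the lower bound. Conversely, suppose that an admissible $A$ attains it. By \eqref{lamstab}, its polyhedral approximations have $\cX\to0$, so $\eta\to0$ uniformly. By Lemma \ref{Rigid}, $A$ coincides with a lamellar set in every ball of radius $10$. A lamellar set is determined by its restriction to any ball of radius $3$, so these sets are all the same. \qed

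\section{Conjecture About Intermediate Volume Fractions}\label{Open}

For $d=p=2$, Theorems \ref{Hex} and \ref{Lam} show that the ground state changes its morphology between $m=0$ and $m=\frac12$. We conjecture that this happens only once: there is $m_*$ such that the ground state is hexagonal for $m<m_*$ and lamellar for $m_*<m\le\frac12$. Replacing the hexagonal cell by a disc suggests that $m_*$ is a little below $0.37$, but this is only a heuristic.

In three dimensions Theorem \ref{Lam} settles the nearly symmetric case. The dilute case, for which \cite{BPR} predicts a BCC lattice, remains open. It is closely related to Gersho's conjecture, where optimality is known locally and among lattices; see \cite{AI,BCR} and the references therein.

\end{document}
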